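# The range of the second-order Calderón–Zygmund estimate for the p-Laplace equation and system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\operatorname{div}(|Du|^{p-2}Du)=f$, with $u$ scalar or vector valued. We prove that the estimate "$f\in L^q$ implies $|Du|^{p-2}Du\in W^{1,q}_{\rm loc}$" holds if and only if its qualitative form holds for $f=0$. For the $p$-Laplace system with $p>4-2\sqrt2$, this gives the estimate for $1<q<2+\varepsilon$, together with the weak $(1,1)$ endpoint. For the planar equation it gives the exact range of $q$ for every $p$. We also prove the gradient Riesz potential estimate for the system for all $1<p<\infty$.

## 1. Introduction

Let $n\ge2$, $N\ge1$, $1<p<\infty$, and $A(\xi)=|\xi|^{p-2}\xi$ for $\xi\in\mathbb R^{N\times n}$. A *solution* is a map $u\in W^{1,p}_{\rm loc}(\Omega;\mathbb R^N)$, $\Omega\subset\mathbb R^n$, whose *stress* $V=A(Du)$ satisfies
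$$\operatorname{div}V=f\in L^1_{\rm loc}.$$
If $f=0$, then $u$ is *$p$-harmonic*. Measure data are treated in Section 9. Write $\langle g\rangle_B$ for the average of $g$ over $B$.

The nonlinear analogue of the Calderón–Zygmund inequality states that $f\in L^q(B_{2R})$ implies $V\in W^{1,q}(B_R)$, with
$$\langle|DV|^q\rangle_{B_R}^{1/q}\le C\Big(R^{-1}\langle|V|\rangle_{B_{2R}}+\langle|f|^q\rangle_{B_{2R}}^{1/q}\Big).\tag{CZ$_q$}$$
Cianchi and Maz'ya [CM1] asked for such a theory when $q\neq2$. Guarnotta and Mosconi [GM] stated it as a conjecture.

### Previous results

* **Equations ($N=1$).** The case $q=2$ is in [CM1]. Exponents near 2, and any fixed $q$ when $p$ is close enough to 2 depending on $q$, are in [GM]. Fractional differentiability is in [AKM, BDW]. The best result is due to De Filippis, Kuusi and Mingione [DKM]. They prove (CZ$_q$) for $1<q<2+\sigma_0$, where $\sigma_0>0$ comes from Gehring's lemma, and a weak $(1,1)$ bound. Their proof uses a scalar obstacle problem.
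* **An obstruction.** For $1<p<2$ the estimate fails in the plane when $q>2/(1-\beta_p)$, where
$$\beta_p=\tfrac16\big(p+\sqrt{p^2+12p-12}\big);$$
see [BDW] and [DKM, Remark 1.7].
* **Systems.** The case $q=2$ was proved for $p>3/2$ in [CM2], and for $p>4-2\sqrt2$ in [BCDM].
* **Potential estimates.** Gradient bounds by the Riesz potential of $f$ are known for equations when $p>1$, and for the system when $p\ge2$ [KM]. See the survey [M].

### New results

For $s\ge1$ consider the qualitative property

> **(H$_s$)** The stress of every $p$-harmonic map belongs to $W^{1,s}_{\rm loc}$.

For a solution in $B_{2R}$ with $V,f\in L^1(B_{2R})$, put
$$E(x,r)=r^{-1}\big\langle|V-\langle V\rangle_{B(x,r)}|\big\rangle_{B(x,r)},\qquad S(x)=\sup_{0<r\le R}E(x,r)\quad(x\in B_R).$$

**Theorem 1.** *Assume (H$_s$) for some $s\ge1$. Then there is $t>s$ such that (CZ$_q$) holds for all $1<q<t$. Moreover, $V$ is approximately differentiable a.e., $|D_{\rm ap}V|\le CS$, and*
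$$\|S\|_{L^{1,\infty}(B_R)}\le C\big(R^{-1}\|V\|_{L^1(B_{2R})}+\|f\|_{L^1(B_{2R})}\big).\tag{1}$$

Thus (CZ$_q$) is equivalent to (H$_q$) for $1<q<\infty$, and the admissible exponents form an open interval $(1,q^*)$, possibly empty.

**Theorem 2.**

(a) *If $N\ge2$ and $p>4-2\sqrt2$, then $q^*>2$ and (1) holds, in every dimension.*

(b) *If $n=2$ and $N=1$, then $q^*=\infty$ for $p\ge2$, and $q^*=2/(1-\beta_p)$ for $1<p<2$.*

(c) *Let $p\ge2$, with $n,N$ arbitrary. Then $q^*=\infty$ if and only if every $p$-harmonic map is in $C^{1,\alpha}_{\rm loc}$ for all $\alpha<1/(p-1)$.*

For $N=1$, the condition in (c) follows from the $C^{p'}$ conjecture, which asserts that solutions with bounded $f$ are in $C^{1,1/(p-1)}_{\rm loc}$. The preprints [LL] and [MWZ] prove that conjecture for $p>2$ near 2 and for large $p$, respectively. Combined with them, (c) gives (CZ$_q$) for **all** $1<q<\infty$, in every dimension, when $2\le p<2+\varepsilon(n)$ or $p>p_0(n)$.

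**Theorem 3.** *Let $1<p<\infty$ and $N\ge1$. For a solution in $B(x,R)$, if the right side below is finite, then $x$ is a Lebesgue point of $V$ and*
$$|V(x)-\langle V\rangle_{B(x,R)}|\le CR\,E(x,R)+C\int_0^R\langle|f|\rangle_{B(x,r)}\,dr .$$

To my knowledge, Theorems 1 and 2 are new beyond the cases listed above, and Theorem 3 is new for systems with $1<p<2$.

I do not decide (H$_1$) for systems with $p\le4-2\sqrt2$, and I do not compute $q^*$ in general for $n\ge3$. Unlike [DKM], this paper treats only the model operator.

### Method

The starting point is an idea of Cao, Cheng and Thalmaier [CCT], building on Coulhon and Duong [CD]. Under a lower Ricci bound, pointwise Hessian bounds for the heat kernel are unavailable. They show that an *integrated* Bochner estimate for solutions of the *homogeneous* equation can replace such bounds in a stopping-time argument, and so reach all $1<q<2$.

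We carry this principle over to the $p$-Laplacian, whose Bochner inequality is the one in [CM1, BCDM]. Where $V$ is close to a nonzero constant, we linearize and bound $S$ by a maximal singular integral. On the remaining, degenerate, cubes, the integrated information (H$_s$) gives geometric decay along a stopping-time tree.

## 2. Tools

Constants depend on $n,N,p$, and on $s,q$ where these occur. The class of solutions is invariant under $(V,f)\mapsto(\lambda V(x_0+r\,\cdot),\lambda rf(x_0+r\,\cdot))$ for $\lambda,r>0$. We write $M$ for the centered maximal operator and $\chi=n/(n-1)$.

**Homogeneous regularity** [U, T]. There is $\alpha_0>0$ such that the stress $W$ of a $p$-harmonic map in $B_1$ satisfies
$$\|W\|_{C^{0,\alpha_0}(B_\rho)}\le C_\rho\|W\|_{L^1(B_1)}\qquad(\rho<1).\tag{2}$$
The usual statement has the energy on the right. The exponent is lowered by the standard interpolation and absorption argument.

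**Linear theory.** For $|\omega|=1$ let
$$\mathbb A_\omega=DA(\omega)=I+(p-2)\,\omega\otimes\omega,\qquad L_\omega=\operatorname{div}(\mathbb A_\omega D\,\cdot\,).$$
These constant-coefficient systems are uniformly elliptic. If $H=Dz$ and $L_\omega z=0$ in a ball $B$ of radius $r$, then for every constant matrix $\zeta$,
$$\sup_{B/2}|DH|\le Cr^{-1}\langle|H-\zeta|\rangle_B .\tag{3}$$

Let $G_\omega$ be the gradient of the fundamental solution of $L_\omega$. It is homogeneous of degree $1-n$ and smooth off the origin, uniformly in $\omega$. Its derivative has mean zero on spheres. Define
$$\mathcal Tf(x)=Mf(x)+\sup_{|\omega|=1}\ \sup_{0<a<b}\Big|\int_{a<|x-y|<b}DG_\omega(x-y)f(y)\,dy\Big|.$$

*The operator $\mathcal T$ is of weak type $(1,1)$ and bounded on $L^q$ for $1<q<\infty$.* This follows by Calderón and Zygmund's method for variable kernels. Expand $DG_\omega$ in nonconstant spherical harmonics $Y_j$, ordered by degree. This gives $\mathcal Tf\le Mf+\sum_jc_jT_j^*f$, where $c_j$ decays faster than any power of $j$ and $T_j^*$ is the maximal singular integral with kernel $Y_j(x/|x|)|x|^{-n}$. The strong and weak norms of $T_j^*$ grow polynomially in $j$. For the weak bound, split the level $\lambda$ into the levels $\lambda/(2j^2)$.

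Finally, let $P=G_\omega*(f1_{B_1})$ and $\rho\le1/2$. Then
$$\langle|P|\rangle_{B_1}\le C\langle|f|\rangle_{B_1},\qquad \big\langle|P-\langle P\rangle_{B_\rho}|\big\rangle_{B_\rho}\le C\rho\,\mathcal Tf(0).\tag{4}$$
The first bound is Fubini's theorem. For the second, the potential of $f1_{B_{2\rho}}$ has average modulus at most $C\rho Mf(0)$ on $B_\rho$. The rest of $P$ has gradient at most $\mathcal Tf(0)+C\rho\int_{|y|>2\rho}|y|^{-n-1}|f|\le C\mathcal Tf(0)$ there.

## 3. Compactness with $L^1$ data

This section gives a version, for all $p>1$, of the $p$-harmonic approximation lemma of [KM]. The truncation technique comes from [BBGGPV, DHM].

Let $T_k(y)=y\min\{1,k/|y|\}$. Its derivative is the identity for $|y|<k$, and $k/|y|$ times an orthogonal projection for $|y|>k$. Test the system with $\eta T_k(u-z)$, where $\eta\ge0$ is a cutoff and $z\in\mathbb R^N$. This gives
$$\int_{|u-z|\le k}\eta|Du|^p\le\int\big(|V||D\eta|+\eta|f|\big)\min\{|u-z|,k\}.\tag{5}$$

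**Lemma 4.** *Let $\int_{B_1}(|V|+|f|)\le1$ and $1/2\le\rho<1$. There are $z_0\in\mathbb R^N$ and $\gamma=\gamma(n,p)>1$ such that, for all $k>0$ and $z\in\mathbb R^N$:*

(a) $\int_{B_\rho\cap\{|u-z|\le k\}}|Du|^p\le C_\rho k$;

(b) $|B_\rho\cap\{|u-z_0|>k\}|\le C_\rho k^{-(p-1)\chi}$;

(c) $\|V\|_{L^\gamma(B_\rho)}\le C_\rho$.

*Proof.* Part (a) follows from (5). All sets below are subsets of $B_\rho$.

Put $\nu(k)=\sup_z|\{|u-z|\le k\}|$, which increases to $|B_\rho|$. Suppose $\nu(k)<|B_\rho|/2\le\nu(2k)$. Covering a ball of radius $2k$ in $\mathbb R^N$ by balls of radius $k/2$, we find $z$ with $|\{|u-z|\le k/2\}|\ge c$. The function $(k-|u-z|)_+$ vanishes on half of $B_\rho$. Poincaré's inequality and (a) give $k^p\le Ck$, so $k\le C$.

Considering $k=1,2,4,\dots$, we obtain $k_1\le C$ and $z_0$ with $|\{|u-z_0|\le k_1\}|\ge|B_\rho|/3$. For $k\ge2k_1$, the Sobolev–Poincaré inequality applied to $(\min\{|u-z_0|,k\}-k/2)_+$ gives
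$$k^p\,|\{|u-z_0|>k\}|^{1/\chi}\le C\int_{|u-z_0|\le k}|Du|^p.\tag{6}$$
This proves (b), which is trivial for $k<2k_1$.

By (a) and (b), $|\{|Du|>\tau\}|\le Ck^{-(p-1)\chi}+Ck\tau^{-p}$. Optimizing in $k$ bounds $V$ in weak $L^{\gamma_0}$, where $\gamma_0=p\chi/(1+(p-1)\chi)>1$. This proves (c). ∎

**Lemma 5.** *Let $u_j$ be solutions in $B_1$ with $\|V_j\|_{L^1}$ bounded and $\|f_j\|_{L^1}\to0$. Then a subsequence of $V_j$ converges in $L^1(B_{3/4})$ to the stress of a $p$-harmonic map in $B_{3/4}$.*

*Proof.* Apply Lemma 4 on $B=B_{7/8}$, and subtract constants so that $z_0=0$. Summing (a) over dyadic levels gives
$$\int_B|Du_j|^p(1+|u_j|)^{-p}\le C.\tag{7}$$
So $T_k(u_j)$ is bounded in $W^{1,p}(B)$ for each $k$. By Rellich's theorem and (b), a subsequence of $u_j$ converges a.e. to a finite map $w$ with $T_k(w)\in W^{1,p}(B)$. Choose $\varepsilon_j\downarrow0$ with $|B\cap\{|u_j-w|>\varepsilon_j\}|\to0$.

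*Convergence of gradients.* Let $v$ be a Lipschitz map and $\eta=(7/8-|x|)_+$. Set
$$y_j=T_{\varepsilon_j}(u_j-v),\qquad\Sigma_j=\{|u_j-v|\le\varepsilon_j\},\qquad\theta_j=\frac{\varepsilon_j}{|u_j-v|}1_{B\setminus\Sigma_j}.$$
Then $0\le\theta_j\le1$. Considering $\{w=v\}$ and $\{w\ne v\}$ separately shows that $\theta_j\to0$ in measure.

By (7), $Dy_j$ is bounded in $L^p(B)$. Since $y_j\to0$ uniformly, $Dy_j\rightharpoonup0$. Off $\Sigma_j$ we have $|Dy_j|\le\theta_j|Du_j-Dv|$, and $Du_j$ is bounded in measure. So $1_{B\setminus\Sigma_j}Dy_j\to0$ in measure, hence in $L^1$. Therefore
$$\int_{\Sigma_j}\eta\,A(Dv):(Du_j-Dv)\to0 .$$

The system gives $\int\eta V_j:Dy_j=O(\varepsilon_j)$. Off $\Sigma_j$ we have $V_j:Dy_j\ge-\theta_j|V_j||Dv|$, and the right side tends to 0 in $L^1$ by (c). Hence
$$\int_{\Sigma_j}\eta\,\big(A(Du_j)-A(Dv)\big):(Du_j-Dv)\to0 .$$
By strict monotonicity, $Du_j\to Dv$ in measure on $\{w=v\}$.

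The Lusin property of the Sobolev maps $T_k(w)$ lets us make $|\{w\ne v\}|$ arbitrarily small. So $Du_j$ converges in measure on $B$ to some $Z$, and a.e. along a subsequence. By (c), $V_j\to W=A(Z)$ in $L^1(B)$. In particular $\operatorname{div}W=0$. Also $D[T_k(w)]=Z$ on $\{|w|<k\}$ for every $k$, and hence $|D[T_k(w)]|\le|Z|$ a.e.

*Finite energy.* Let $J(k,\rho)=\int_{B_\rho\cap\{|w|\le k\}}|Z|^p$. In this paragraph constants may depend on $w$ and the radii. Suppose $J(k,\rho)\le Ck^a$ for $k\ge1$, with $0<a\le1$. By Fatou's lemma this holds for $a=1$ and $\rho=7/8$.

The argument for (6) gives $|B_\rho\cap\{|w|>k\}|\le Ck^{(a-p)\chi}$. By Hölder's inequality,
$$\int_{B_\rho\cap\{k<|w|\le2k\}}|W|\le Ck^{a-1-2\sigma},\qquad 2\sigma=\frac{(p-1)(\chi-1)}p .$$
Thus $|W||w|^{1-b}\in L^1(B_\rho)$ for $b=(a-\sigma)_+$. Pass to the limit in (5) and use $\min\{|w|,k\}\le k^b|w|^{1-b}$. This gives $J(k,\rho')\le Ck^b$ for every $\rho'<\rho$.

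After finitely many steps we reach $b=0$, so $Z\in L^p(B_{3/4})$. By Poincaré's inequality, $T_k(w)$ is then bounded in $W^{1,p}(B_{3/4})$ uniformly in $k$. Hence $w\in W^{1,p}(B_{3/4})$ and $Dw=Z$. ∎

Arguing by contradiction and using (2), we obtain the following form.

**Corollary 6.** *There is $C_0$, and for each $\varepsilon\in(0,1)$ there is $\delta(\varepsilon)>0$, with the following property. Let $u$ be a solution in a ball $B$ of radius $r$, with $\langle|V|\rangle_B\le\Lambda$ and $r\langle|f|\rangle_B\le\delta(\varepsilon)\Lambda$. Then there is a field $W$ with*
$$\langle|V-W|\rangle_{B/2}\le\varepsilon\Lambda,\qquad\sup_{B/2}|W|+r^{\alpha_0}[W]_{C^{0,\alpha_0}(B/2)}\le C_0\Lambda .$$

## 4. Linearization with a superlinear error

**Lemma 7.** *Let $\kappa=1/(2n+2)$. Let $u$ be a solution in a ball $B$ of radius $r$. For a constant matrix $V_0\ne0$, put $\omega=V_0/|V_0|$ and*
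$$a=\langle|V-V_0|\rangle_B+r\langle|f|\rangle_B .$$
*Then there is $z\in W^{1,1}(B/20)$ with $L_\omega z=f$ in $B/20$ and*
$$\langle|V-V_0-\mathbb A_\omega Dz|\rangle_{B/20}\le Ca\,(a/|V_0|)^\kappa .$$

*Proof.* Normalize so that $B=B_{10}$ and $V_0=\omega$. If $a=0$, or if $a$ exceeds a fixed small constant, take $Dz=G_\omega*(f1_B)$. So assume that $a>0$ is small.

Put $F=|V-\omega|$, and extend $F$ and $f$ by zero outside $B_{10}$. Let
$$\eta=\min\{1,(3-4|x|)_+\},\qquad I=\int\eta\min\{F,F^2\}<\infty .$$
The fractional maximal function $M_1f(x)=\sup_\rho\rho\langle|f|\rangle_{B(x,\rho)}$ satisfies $|\{M_1f>\delta\}|\le C(a/\delta)^\chi$. Set
$$K=2^n+2C_0+2,\qquad U=\{MF>K\}\cup\{M_1f>1\}.$$
Then $|U|\le Ca$.

*Step 1: a good-$\lambda$ estimate.* We claim that for every $\varepsilon\in(0,1)$,
$$\int_U\eta(1+F)\le C\varepsilon I+C_\varepsilon a^{1+1/n}.\tag{8}$$

For $x\in B_{3/4}\cap\{MF>K\}$, take the largest ball centered at $x$ on which $F$ has average 1. Its radius is at most $Ca^{1/n}$, and larger concentric balls have smaller averages. By Vitali's lemma, select disjoint balls $B_i=B(x_i,\rho_i)$ among these such that the $5B_i$ cover $B_{3/4}\cap\{MF>K\}$. Since $a$ is small, $20B_i\subset B_{10}$.

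We have $\sum|B_i|\le Ca$. From $F\le\frac12+2\min\{F,F^2\}$ we get $|B_i|\le4\int_{B_i}\min\{F,F^2\}$. As $\eta$ is Lipschitz,
$$\sum_i|B_i|\sup_{5B_i}\eta\le4I+Ca^{1+1/n}.\tag{9}$$

Suppose first that $20\rho_i\langle|f|\rangle_{20B_i}\le2\delta(\varepsilon)$. Corollary 6 with $\Lambda=2$ gives $W$ such that
$$F\le2C_0+1+|V-W|\ \text{ on }10B_i,\qquad\int_{10B_i}|V-W|\le C\varepsilon|B_i|.$$
On balls centered in $5B_i$ with radius at least $5\rho_i$, the average of $F$ is at most $2^n$. Smaller balls centered in $5B_i$ lie in $10B_i$. Hence
$$5B_i\cap\{MF>K\}\subset\{M(|V-W|1_{10B_i})>1\},$$
and so $\int_{5B_i\cap\{MF>K\}}(1+F)\le C\varepsilon|B_i|$. We sum these contributions using (9).

Every other $B_i$ lies in $\{M_1f>c\,\delta(\varepsilon)\}$ and satisfies $\int_{5B_i}(1+F)\le C|B_i|$. These balls contribute at most $C_\varepsilon a^\chi$. On $U\setminus\{MF>K\}$ we have $F\le K$ a.e., which contributes at most $Ca^\chi$. Since $\chi\ge1+1/n$, (8) follows.

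*Step 2: Lipschitz truncation*, in the spirit of [AF]. Let $x\in B_1\setminus U$ be a Lebesgue point of $u$, and let $\rho\le4$. Lemma 4(b), rescaled to $B(x,2\rho)$, gives a vector $z(x,\rho)$ such that $|u-z(x,\rho)|\le C\rho$ on all but a fraction $4^{-n}$ of $B(x,\rho)$.

The exceptional sets for $\rho$ and $\rho/2$ cannot cover $B(x,\rho/2)$. So $|z(x,\rho)-z(x,\rho/2)|\le C\rho$, and summing gives $|u(x)-z(x,\rho)|\le C\rho$. If $y$ is another such point and $\rho=2|x-y|$, the same overlap argument gives $|z(x,\rho)-z(y,\rho)|\le C\rho$. Thus $|u(x)-u(y)|\le C|x-y|$.

Extend $u(x)-\omega x$ from these points to a Lipschitz map on $B_1$ and subtract its mean. The resulting map $v$ satisfies $|Dv|\le C$, and $Dv=Du-\omega$ a.e. on $B_1\setminus U$.

On that set $F\le K$. The map $A$ is a strictly monotone homeomorphism, is smooth near $\omega$ with positive definite derivative, and fixes $\omega$. Hence, a.e. on $B_1\setminus U$,
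$$|Dv|\le CF,\qquad(V-\omega):Dv\ge cF^2,\qquad|V-\omega-\mathbb A_\omega Dv|\le CF^2.\tag{10}$$
In particular $\|v\|_{L^1}\le C\|Dv\|_{L^1}\le Ca$. Since $v$ is Lipschitz, $\|v\|_\infty\le Ca^{1/(n+1)}$. None of these constants depends on $\varepsilon$.

*Step 3: absorption.* Put $b=a^{1+1/(n+1)}$. Testing $\operatorname{div}(V-\omega)=f$ with $\eta v$ gives $\int\eta(V-\omega):Dv\le Cb$. By (10) and (8),
$$I\le Cb+C\int_U\eta F\le C_\varepsilon b+C\varepsilon I .$$
Fix $\varepsilon$ small. Then $I+\int_U\eta(1+F)\le Cb$.

Consequently $X=(V-\omega-\mathbb A_\omega Dv)1_{B_{1/2}}$ satisfies $\|X\|_1\le Cb$. Lemma 4(c) gives $\|X\|_\gamma\le C$. By interpolation, $\|X\|_{\gamma_1}\le Ca^{1+\kappa}$ for a fixed $\gamma_1>1$ close to 1.

Solve $L_\omega y=\operatorname{div}X$ in $\mathbb R^n$ with $\|Dy\|_{\gamma_1}\le C\|X\|_{\gamma_1}$, and put $z=v+y$. In $B_{1/2}$ we have $L_\omega z=f$ and $V-\omega-\mathbb A_\omega Dz=X-\mathbb A_\omega Dy$. ∎

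## 5. Nondegenerate balls

**Proposition 8.** *There is $\varepsilon_0>0$ with the following property. Let $u$ be a solution in $B(x,r)$, with $f\in L^1(\mathbb R^n)$ and $\langle V\rangle_{B(x,r)}\ne0$. Put $e=E(x,r)+\mathcal Tf(x)$. If $re\le\varepsilon_0|\langle V\rangle_{B(x,r)}|$, then $E(x,\rho)\le Ce$ for all $\rho\le r$.*

*Proof.* Normalize so that $x=0$, $r=1$ and $|\langle V\rangle_{B_1}|=1$. Let $r_k=20^{-k}$ and $B^k=B_{r_k}$. We show by induction that
$$E(0,r_k)\le\Lambda:=C_1e .$$
This holds for $k=0,1$ if $C_1\ge2\cdot20^{n+1}$. We assume it for $k\le m$ and deduce it for $k=m+2$, by telescoping as in the perturbative proof of Schauder estimates.

Put $V_0=\langle V\rangle_{B^m}$. Comparing consecutive averages gives
$$\langle|V-V_0|\rangle_{B^k}+r_k\langle|f|\rangle_{B^k}\le C\Lambda r_k\qquad(k\le m).$$
In particular $|V_0|\ge1/2$ if $C_1\varepsilon_0$ is small. Let $\omega=V_0/|V_0|$ and $P=G_\omega*(f1_{B_1})$.

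Apply Lemma 7 on each $B^k$, $k\le m$, with this same $V_0$. It gives gradients $H_k=Dz_k-P$ of $L_\omega$-harmonic maps on $B^{k+1}$ with
$$\big\langle|V-V_0-\mathbb A_\omega(P+H_k)|\big\rangle_{B^{k+1}}\le C(\Lambda r_k)^{1+\kappa}.\tag{11}$$
By (3), (4) and (11),
$$\sup_{B^2}|DH_0|\le C(e+\Lambda^{1+\kappa}),\qquad\sup_{B^{k+2}}|DH_k-DH_{k-1}|\le C\Lambda^{1+\kappa}r_k^\kappa\quad(1\le k\le m).$$
Summing, $|DH_m|\le C(e+\Lambda^{1+\kappa})$ on $B^{m+2}$. Now (11) with $k=m$ and (4) give
$$E(0,r_{m+2})\le C_2(e+\Lambda^{1+\kappa}),$$
with $C_2$ independent of $m$ and $C_1$. Take $C_1\ge2C_2$, and then $\varepsilon_0$ so small that $C_2(C_1\varepsilon_0)^\kappa\le1/2$. This closes the induction. Intermediate radii cost only a constant factor. ∎

## 6. Degenerate cubes and the proof of Theorem 1

For a half-open cube $Q$ of diameter $d_Q$, let $B_Q$ be the concentric ball of radius $r_Q=4d_Q$. Every proper dyadic subcube $Q'$ satisfies $B_{Q'}\subset\frac58B_Q$. Put
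$$h(Q)=r_Q^{-1}\langle|V|\rangle_{B_Q},\qquad E(Q)=r_Q^{-1}\big\langle|V-\langle V\rangle_{B_Q}|\big\rangle_{B_Q}.$$
Call $Q$ *degenerate* if $E(Q)\ge\varepsilon_1h(Q)$. Here $\varepsilon_1\in(0,1/2)$ is fixed so small that the following two statements hold.

* **(i)** If $Q$ is nondegenerate, $x\in Q$ and $r=3d_Q$, then $E(x,r)\le\frac12\varepsilon_0h(Q)$ and $|\langle V\rangle_{B(x,r)}|\ge rh(Q)>0$.
* **(ii)** If $W$ is the stress of a $p$-harmonic map in $B_{3/4}$ and $\int_{B_{3/4}}|W-V_0|\le\varepsilon_1|B_1|$ with $\frac12\le|V_0|\le1$, then $W$ has no zero in $\overline{B_{5/8}}$.

For small $\varepsilon_1$, (i) follows from $B(x,r)\subset B_Q$, and (ii) follows from (2).

The next lemma is the only place where (H$_s$) is used.

**Lemma 9.** *Assume (H$_s$). There are $\delta_0\in(0,1)$ and $k_0\in\mathbb N$ with the following property. If $u$ is a solution in $B_Q$ and $\langle|f|\rangle_{B_Q}\le\delta_0h(Q)$, then for some $k=k(Q)\in\{1,\dots,k_0\}$ the degenerate dyadic subcubes $Q'$ of generation $k$ satisfy*
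$$\sum|Q'|\,h(Q')^s\le\tfrac14|Q|\,h(Q)^s,\tag{12}$$
*and there are no such subcubes if $Q$ is nondegenerate.*

*Proof.* The case $h(Q)=0$ is trivial. Normalize so that $B_Q=B_1$ and $h(Q)=1$. If the lemma fails, take counterexamples $u_j$ for $\delta_0=1/j$ and $k_0=j$. By Lemma 5 we may assume that $V_j\to W$ in $L^1(B_{3/4})$, where $W$ is the stress of a $p$-harmonic map.

Let $\mathcal D_k$ be the family of subcubes of generation $k$ that are degenerate for $W$. Nondegeneracy is a strict inequality. So, for fixed $k$ and large $j$, every subcube of generation $k$ that is degenerate for $V_j$ lies in $\mathcal D_k$. For $Q'\in\mathcal D_k$,
$$\sup_{B_{Q'}}|W|\le(1+\varepsilon_1^{-1})\operatorname*{osc}_{B_{Q'}}W\le C2^{-k\alpha_0}.\tag{13}$$

If $Q$ is nondegenerate for infinitely many $j$, then $W$ satisfies the hypothesis of (ii). By (13), $\mathcal D_k$ is then empty for large $k$. This is a contradiction.

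Otherwise (12) must fail for each fixed $k$ and all large $j$. But by Poincaré's inequality, bounded overlap and (13),
$$\sum_{\mathcal D_k}|Q'|h_W(Q')^s\le\varepsilon_1^{-s}\sum_{\mathcal D_k}|Q'|E_W(Q')^s\le C\int_{B_{5/8}\cap\{|W|\le C2^{-k\alpha_0}\}}|DW|^s .$$
The right side tends to 0 as $k\to\infty$, because $DW\in L^s(B_{5/8})$ and $DW=0$ a.e. on $\{W=0\}$. Choose $k$ making it less than $|Q|/8$. Then (12) holds for $V_j$ when $j$ is large, again a contradiction. ∎

Define $t>s$ by $k_0(n+1)(t-s)=1$. Since $h(Q')\le2^{k_0(n+1)}h(Q)$, inequality (12) implies
$$\sum|Q'|\,h(Q')^t\le\tfrac12|Q|\,h(Q)^t.\tag{14}$$

### Proof of Theorem 1

Extend $f$ by zero outside $B_{2R}$ and put $g=R^{-1}\langle|V|\rangle_{B_{2R}}+\mathcal Tf$. We prove that for all $\lambda>0$,
$$|B_R\cap\{S>\lambda\}|\le C\int_{B_{2R}}\min\{1,(g/\lambda)^t\}.\tag{15}$$

Cover $B_R$ by $C(n)$ cubes of diameter $R/10$ that meet $B_R$. Fix one of them, $Q_0$. Then $B_{Q_0}\subset B_{2R}$. Radii between $3d_{Q_0}$ and $R$ contribute at most $Cg$ to $S$, so we need only consider radii up to $3d_{Q_0}$. We may assume $h(Q_0)>0$.

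*Step 1: the tree.* For dyadic $Q\subset Q_0$ let
$$m(Q)=h(Q_0)+\max\big\{\langle|f|\rangle_{B_{Q''}}:\ Q''\text{ dyadic},\ Q\subset Q''\subset Q_0\big\}.$$
This quantity does not decrease on passing to subcubes, and $m(Q)\le Cg$ on $B_Q$.

Call $Q$ *quiet* if $m(Q)\le\delta_0h(Q)$. The cube $Q_0$ is not quiet. Build a tree starting from $Q_0$ as follows. The children of a quiet cube $Q$ are all its subcubes of generation $k(Q)$. The children of any other cube are its subcubes of generation 1.

Call a cube of the tree *active* if it is quiet and degenerate. By Lemma 9, the parent of an active cube is either active or not quiet. In the second case, call the active cube a *root*.

Every active cube is joined to a unique root by a chain of active cubes. By (14), the active cubes $Q'$ belonging to a root $Q$ satisfy
$$\sum|Q'|\,h(Q')^t\le2|Q|\,h(Q)^t.\tag{16}$$

*Step 2: packing the roots.* Let $Q$ be a root with parent $\hat Q$. Then
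$$h(\hat Q)<m(\hat Q)/\delta_0\le m(Q)/\delta_0\le h(Q)\le Ch(\hat Q).$$
So these quantities are all comparable, and $h(Q)\le Cg$ on $B_Q$. Lemma 4(c), rescaled to $B_{\hat Q}$, gives
$$\langle|V|^\gamma\rangle_{B_Q}^{1/\gamma}\le Cr_{\hat Q}\big(h(\hat Q)+m(\hat Q)\big)\le C\langle|V|\rangle_{B_Q}.$$

Consider
$$Z_Q=\big\{x\in B_Q:\ \tfrac12r_Qh(Q)\le|V(x)|\le C_3r_Qh(Q)\big\}.$$
Splitting the average of $|V|$ into three ranges gives
$$1\le\tfrac12+C_3|Z_Q|/|B_Q|+CC_3^{1-\gamma}.$$
For a large fixed $C_3$, this yields $|Z_Q|\ge c|Q|$.

Now restrict to roots with $\lambda/2<h(Q)\le\lambda$. If $x\in Z_Q$, then $x\in B_Q$ and $r_Q$ is comparable to $|V(x)|/\lambda$. For given $x$, only boundedly many dyadic cubes have these two properties. So the sets $Z_Q$ have bounded overlap, and
$$\sum_{\text{roots }Q:\ \lambda/2<h(Q)\le\lambda}|Q|\le C\,|B_{2R}\cap\{g>c\lambda\}|.\tag{17}$$

Let $h^*(x)$ be the supremum of $h(Q)$ over active cubes containing $x$, or 0 if there are none. Roots with $h(Q)>\lambda$ lie in $\{g>c\lambda\}$. For the other roots, use Chebyshev's inequality, (16) and (17). This gives
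$$|\{h^*>\lambda\}|\le C\sum_{j\ge0}2^{-jt}\,|B_{2R}\cap\{g>c2^{-j}\lambda\}|\le C\int_{B_{2R}}\min\{1,(g/\lambda)^t\}.\tag{18}$$

*Step 3: a pointwise bound.* Fix $x\in Q_0$ and put $\Lambda=g(x)+h^*(x)$. Let $Q_0\supset Q_1\supset\cdots$ be the cubes of the tree containing $x$.

There is a constant $C_4\ge2/\varepsilon_0$ such that $h(Q_j)\le C_4\Lambda$ whenever $Q_j$ is active or not quiet. Let $i\ge1$ be the first index with $h(Q_i)>C_4\Lambda$, or $i=\infty$ if there is none. For $j<i$ and $3d_{Q_{j+1}}\le\rho\le3d_{Q_j}$,
$$E(x,\rho)\le Ch(Q_j)\le C\Lambda .$$

If $i<\infty$, then $Q_i$ is nondegenerate and $\mathcal Tf(x)\le\frac12\varepsilon_0h(Q_i)$. By (i), Proposition 8 applies on $B(x,3d_{Q_i})$. It gives
$$E(x,\rho)\le Ch(Q_i)\le Ch(Q_{i-1})\le C\Lambda\qquad(\rho\le3d_{Q_i}).$$
Thus $S\le C(g+h^*)$ on $Q_0\cap B_R$. With (18), this proves (15).

*Step 4: conclusion.* Integrating (15) against $\lambda^{q-1}d\lambda$ gives $\|S\|_{L^q(B_R)}\le C\|g\|_{L^q(B_{2R})}$ for $1<q<t$. Since $t>1$, (15) also gives $\|S\|_{L^{1,\infty}(B_R)}\le C\|g\|_{L^{1,\infty}(B_{2R})}$. These norms of $g$ are controlled by the bounds for $\mathcal T$, and (1) follows.

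Finally, telescoping averages gives
$$|V(x)-V(y)|\le C|x-y|\,(S(x)+S(y))$$
for Lebesgue points $x,y\in B_R$ with $|x-y|\le R/2$. So $V$ is locally Lipschitz on each set $\{S\le\lambda\}$, up to a null set. Hence it is approximately differentiable a.e., with $|D_{\rm ap}V|\le CS$. If $S\in L^q$, the pointwise characterization of Sobolev spaces [H] gives $V\in W^{1,q}(B_R)$, and (CZ$_q$) follows. ∎

## 7. Proof of Theorem 2

We use the following local theorem from [CM1] ($N=1$, $p>1$) and [BCDM] ($N\ge2$, $p>4-2\sqrt2$): if $f\in L^2_{\rm loc}$, then $V\in W^{1,2}_{\rm loc}$. We need only the case $f=0$, which is (H$_2$).

**(a)** Apply Theorem 1 with $s=2$.

**(b)** The case $p=2$ is classical, so let $p\ne2$ and $p'=p/(p-1)$. In the plane, the stress $W$ of a $p$-harmonic function is locally the rotated gradient of a $p'$-harmonic function. Every $p'$-harmonic function arises locally in this way.

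Write $1+\beta_p=k+\alpha$, with $k\ge1$ an integer and $0<\alpha\le1$. The theorem of Iwaniec and Manfredi [IM] states that planar $p'$-harmonic functions belong to
$$C^{k,\alpha}_{\rm loc}\cap W^{k+2,\ell}_{\rm loc}\qquad\text{for }1\le\ell<\frac2{2-\alpha},$$
and that this Hölder class is optimal.

If $p>2$, then $\beta_p>1$, so $W\in C^1$. Hence (H$_s$) holds for all $s$.

If $p<2$, then $k=1$ and $\alpha=\beta_p<1$. Sobolev's embedding gives (H$_s$) for $s<2/(1-\beta_p)$. Morrey's embedding and optimality exclude (H$_s$) for $s>2/(1-\beta_p)$. Theorem 1 gives the result. Since the range is open, the estimate also fails at $q=2/(1-\beta_p)$.

**(c)** If $q^*=\infty$, then stresses of $p$-harmonic maps are locally Hölder continuous with every exponent below 1. Since $A^{-1}$ is Hölder continuous with exponent $1/(p-1)$, the stated regularity follows.

Conversely, assume this regularity and fix $1<q<\infty$. By Theorem 1 it suffices to prove (H$_q$). Let $w$ be $p$-harmonic near $\overline{B_{Q_0}}$, with stress $W$. Constants may now depend on $w$ and $Q_0$.

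Property (H$_1$) holds, and $f=0$. So Lemma 9 with $s=1$ applies to every cube. Build the tree with every cube declared quiet. The degenerate cubes at depth $i$ then satisfy
$$\sum|Q|\,h(Q)\le C4^{-i},\qquad r_Q\ge c\,2^{-ik_0}.$$

On $B_Q$, for such a cube, the first inequality in (13) gives
$$\sup|Dw|^{p-1}\le C\operatorname{osc}W\le C\sup|Dw|^{p-2}\operatorname{osc}Dw .$$
Hence $\sup_{B_Q}|Dw|\le C_\alpha r_Q^\alpha$ for all $\alpha<1/(p-1)$. That is, $h(Q)\le C_\sigma r_Q^{-\sigma}$ for all $\sigma>0$.

Choose $\sigma$ with $k_0\sigma(q-1)\le1$. Then
$$\int(h^*)^q\le\sum_{Q\text{ active}}|Q|\,h(Q)^q\le C\sum_i2^{-i}<\infty .$$
Step 3 above, with $\Lambda=h(Q_0)+h^*(x)$, bounds $\sup_{\rho\le3d_{Q_0}}E(x,\rho)$ by $C\Lambda$. As in Step 4, $W\in W^{1,q}$ in the interior of $Q_0$. This proves (H$_q$). ∎

## 8. Proof of Theorem 3

We use the degenerate/nondegenerate alternative of [KM]. Corollary 6 and Lemma 7 make it available for all $p>1$, and neither uses (H$_s$).

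Put $e(r)=rE(x,r)$ and $\phi(r)=r\langle|f|\rangle_{B(x,r)}$. We find constants $\theta_1,\theta_2\le1/40$ such that, for each $r\le R$,
$$e(\theta r)\le\tfrac12e(r)+C\phi(r)\qquad\text{for some }\theta\in\{\theta_1,\theta_2\}.\tag{19}$$

Let $\delta'\in(0,1)$ be a constant chosen last. If $\phi(r)\ge\delta'e(r)$, then (19) follows from $e(\theta r)\le2\theta^{-n}e(r)$. So assume $\phi(r)<\delta'e(r)$. Put $B=B(x,r)$ and $V_0=\langle V\rangle_B$.

*Case 1: $e(r)\le\varepsilon|V_0|$.* Apply Lemma 7 and write $Dz=H+G_\omega*(f1_B)$. By (3) and the first bound in (4),
$$e(\theta r)\le C\big(\theta+\theta^{-n}(\varepsilon^\kappa+\delta')\big)e(r).$$
Fix $\theta=\theta_1$, and then $\varepsilon$, so that this is at most $e(r)/2$ for all small $\delta'$.

*Case 2: $e(r)>\varepsilon|V_0|$.* Apply Corollary 6 with $\Lambda=(1+1/\varepsilon)e(r)$ and accuracy $\varepsilon'$. If $\delta'\le\delta(\varepsilon')$, it gives
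$$e(\theta r)\le C(\theta^{\alpha_0}+\theta^{-n}\varepsilon')\Lambda .$$
Fix $\theta=\theta_2$, then $\varepsilon'$, then $\delta'$. This proves (19).

Iterate (19) from $r_0=R/2$ to obtain radii $r_k$. We have $\phi(r_k)\le2^n\int_{r_k}^{2r_k}\langle|f|\rangle_{B(x,r)}\,dr$, and these intervals are disjoint. Hence
$$\sum_ke(r_k)\le Ce(R)+C\int_0^R\langle|f|\rangle_{B(x,r)}\,dr .$$
Consecutive averages of $V$ differ by at most $Ce(r_k)$, and $e(r_k)\to0$. The theorem follows. ∎

## 9. Measure data

The estimates pass to solutions obtained as limits of approximations, which may have infinite energy. Suppose that stresses $V_j$ of solutions converge to $V$ in $L^1_{\rm loc}(\Omega)$, and let $B_{2R}\Subset\Omega$. Then $S\le\liminf S_j$ pointwise.

If $f_j\to f$ in $L^1_{\rm loc}$, the weak type of $\mathcal T$ gives $g_j\to g$ in measure. By Fatou's lemma and dominated convergence, (15) holds for the limit. Hence so does (CZ$_q$), for $1<q<q^*$.

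If instead $\limsup_j\int_B|f_j|\le|\mu|(\overline B)$ for a Radon measure $\mu$ and all balls $B\Subset\Omega$, then (1) and (19) pass to the limit. So the weak-type bound of Theorem 1, under (H$_1$), and Theorem 3 hold with $|\mu|$ in place of $|f|\,dx$, measured on closed balls.
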